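\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\done}{\hfill\rule{4pt}{9pt}\bigbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1)\ {\em #2}\par\medskip\noindent\ignorespaces}
\newcommand{\dd}{\hbox{-}}

\title{Holes of consecutive lengths in graphs\\ with bounded clique number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all $\kappa$ and $\nu$, every graph with clique number at most $\kappa$ and sufficiently large chromatic number has induced cycles of $\nu$ consecutive lengths. This was conjectured by Scott and Seymour, who proved it for triangle-free graphs and for $\nu=2$, and it strengthens their theorem that such graphs have induced cycles of every residue. It follows that forbidding the induced cycles with lengths in any set with bounded gaps gives a $\chi$-bounded class. We also deduce, from theorems of K\"uhn and Osthus and of Liu and Montgomery, that the powers of two have the same property.
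\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and the clique number of $G$, and $\chi(X)$ for $\chi(G[X])$ when $X\subseteq V(G)$. The {\em length} of a path or cycle is its number of edges, and a {\em hole} is an induced cycle of length four or more.

Which lengths have to occur among the holes of a graph whose clique number is bounded and whose chromatic number is huge? No finite list of lengths will do, since girth and chromatic number can be large simultaneously~\cite{erdos}. Gy\'arf\'as~\cite{gyarfas} conjectured that there must be an odd hole, a long hole, and a long odd hole, and these three statements were proved in~\cite{oddholes,longholes,longoddholes} respectively. In the triangle-free case, Bonamy, Charbit and Thomass\'e~\cite{bonamy} found a hole of length divisible by three. All these results follow from a theorem of Scott and Seymour~\cite{residues}:

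\begin{thm}\label{residue}
For all integers $\kappa\ge 0$ and $\ell\ge 1$ there is an integer $c$ such that, if $\omega(G)\le\kappa$ and $\chi(G)>c$, then every residue class modulo $\ell$ contains the length of a hole of $G$.
\end{thm}

In the absence of triangles they had already shown more~\cite{consecutive}:

\begin{thm}\label{trianglefree}
For every integer $\nu\ge 1$ there is an integer $c$ such that, if $G$ is triangle-free and $\chi(G)>c$, then the hole lengths of $G$ include $\nu$ consecutive integers.
\end{thm}

They conjectured in~\cite{consecutive}, and again in~\cite[1.8]{residues}, that any bound on the clique number can replace the exclusion of triangles. As far as we know, the best previous result towards this is~\cite[1.9]{residues}, which gives two long holes of consecutive lengths; the same paper reports an unpublished argument for three. Our main result is the full conjecture.

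\begin{thm}\label{main}
For all integers $\kappa\ge 0$ and $\nu\ge 1$ there is an integer $c$ such that, if $\omega(G)\le\kappa$ and $\chi(G)>c$, then the hole lengths of $G$ include $\nu$ consecutive integers.
\end{thm}

This contains both \ref{residue} and \ref{trianglefree}. The proof also shows that a large part of the graph can be kept away from all $\nu$ holes at once. Two sets of vertices are {\em anticomplete} if they are disjoint and no edge joins them. A {\em $\nu$-interval} in $G$ is a sequence of holes $H_1,\dots,H_\nu$ in which each hole after the first is one edge longer than its predecessor. It is {\em $d$-peripheral} if some $X\subseteq V(G)$ with $\chi(X)>d$ is anticomplete to $V(H_1)\cup\dots\cup V(H_\nu)$. We will prove:

\begin{thm}\label{peripheral}
For all integers $\kappa,d\ge 0$ and $\nu\ge 1$ there is an integer $c$ such that, if $\omega(G)\le\kappa$ and $\chi(G)>c$, then $G$ has a $d$-peripheral $\nu$-interval.
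\end{thm}

A set $F$ of positive integers has {\em bounded gaps} if, for some $\nu$, it meets every set of $\nu$ consecutive positive integers. The next statement was proved in~\cite[1.4]{residues} when the sets $F_i$ are residue classes.

\begin{thm}\label{gaps}
Let $\kappa\ge 0$, and let $F_1,\dots,F_n$ be sets of positive integers with bounded gaps. There is an integer $c$ such that, if $\omega(G)\le\kappa$ and $\chi(G)>c$, then $G$ has holes $H_1,\dots,H_n$ with pairwise anticomplete vertex sets, where the length of $H_i$ belongs to $F_i$ for each $i$.
\end{thm}

\noindent{\bf Proof of \ref{gaps}, assuming \ref{peripheral}.}\ \
We use induction on $n$, the case $n=0$ being trivial. Let $d\ge 0$ be a constant that works for $F_1,\dots,F_{n-1}$, and choose $\nu$ such that $F_n$ meets every set of $\nu$ consecutive positive integers. If $\chi(G)$ is large enough, \ref{peripheral} provides a $\nu$-interval and a set $X$ with $\chi(X)>d$ anticomplete to all its holes. One of these holes has length in $F_n$; take it as $H_n$, and find $H_1,\dots,H_{n-1}$ in $G[X]$.\done

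Following~\cite{consecutive}, call $F$ {\em constricting} if for each $\kappa$ the graphs with clique number at most $\kappa$ and no hole of length in $F$ have bounded chromatic number. By \ref{gaps}, every set with bounded gaps is constricting, which is the form of the conjecture given in~\cite[1.5]{consecutive}. Scott and Seymour also asked~\cite[1.6, 1.7]{consecutive} whether a constricting set can have density zero, or have gaps tending to infinity. In the last section we point out that both answers are positive, as a short consequence of known theorems about average degree:

\begin{thm}\label{powers}
The set $\{4,8,16,32,\dots\}$ of powers of two is constricting.
\end{thm}

As in~\cite{consecutive,residues}, the proof of \ref{peripheral} divides according to whether balls of bounded radius have large chromatic number. Distances are measured in $G$ unless we say otherwise. Let $N^\rho[v]$ be the set of vertices at distance at most $\rho$ from $v$, and let $\chi^\rho(G)$ be the maximum of $\chi(N^\rho[v])$ over $v\in V(G)$ (zero if $G$ is null). An {\em ideal} is a class of graphs closed under taking induced subgraphs. An ideal $\mathcal C$ is {\em $\rho$-controlled} if there is a non-decreasing function $\phi$ on the non-negative integers with $\chi(G)\le\phi(\chi^\rho(G))$ for all $G\in\mathcal C$. Such ideals are dealt with by the following part of~\cite[1.10]{residues}.

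\begin{thm}\label{controlled}
Let $\rho\ge 3$, $\kappa\ge 0$ and $\ell\ge 8\rho^2+6\rho$ be integers, and let $\mathcal C$ be a $\rho$-controlled ideal. There is an integer $c$ such that every $G\in\mathcal C$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ has a hole of length exactly $\ell$.
\end{thm}

Our contribution is the complementary case. For integers $\rho,\tau\ge 1$, say that $G$ is {\em $(\rho,\tau)$-tame} if $\chi^\rho(G)\le\tau$, and $\chi(J)\le\tau$ for all induced subgraphs $J$ with $\omega(J)<\omega(G)$.

\begin{thm}\label{tame}
Let $\nu,\tau\ge 1$ and $d\ge 0$ be integers, and let $G$ be $(5\nu+6,\tau)$-tame, with $\chi(G)>1000(d+\nu\tau^2)$. Then $G$ has a $d$-peripheral $\nu$-interval.
\end{thm}

Both the radius and the bound are linear in $\nu$ here. For comparison, the corresponding step for triangle-free graphs in~\cite{consecutive} uses a radius exponential in $\nu$.

\bigskip
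\noindent{\bf Proof of \ref{peripheral}, assuming \ref{tame}.}\ \
Fix $\nu$ and $d$, and use induction on $\kappa$. If $\kappa\le 1$ we can take $c=1$. So let $\kappa\ge 2$, and let $\tau_0\ge 1$ be a constant that works for $\kappa-1$. Let $\mathcal C$ be the class of graphs with clique number at most $\kappa$ and no $d$-peripheral $\nu$-interval. This is an ideal, and its members with clique number less than $\kappa$ are $\tau_0$-colourable.

Put $\rho=5\nu+6$. Every $G\in\mathcal C$ is $(\rho,\tau)$-tame for $\tau=\max(\tau_0,\chi^\rho(G))$, and so $\chi(G)\le 1000(d+\nu\tau^2)$ by \ref{tame}. Hence $\mathcal C$ is $\rho$-controlled. Let $\ell=8\rho^2+6\rho$. By \ref{controlled} there is an integer $c\ge d+\nu(\ell+\nu)(\tau_0+1)$ such that every $G\in\mathcal C$ with $\chi(G)>c$ has holes of all the lengths $\ell+1,\dots,\ell+\nu$. Suppose that there is such a graph $G$. These $\nu$ holes have at most $\nu(\ell+\nu)$ vertices in total, and $\chi(N^1[v])\le\tau_0+1$ for every vertex $v$. So the holes form a $d$-peripheral $\nu$-interval, contradicting $G\in\mathcal C$. Thus all members of $\mathcal C$ are $c$-colourable, and \ref{peripheral} follows.\done

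The holes in \ref{tame} will consist of a common path ending at a vertex $y$, a short path starting at $y$, and a return path of a standard length. So the task is to find short induced paths of many consecutive lengths from one vertex, positioned so that they can all be completed in this way. We do not try to build them at a single vertex. Instead we maintain an ordered set of large chromatic number in which {\em every} vertex has such paths, avoiding all later vertices, and we gain one more length by changing the order. This is done in section~\ref{sec:regrading}, and the holes are completed in section~\ref{sec:closing}.

The framework of gradings, square edges and showers is taken from~\cite{longoddholes,consecutive,residues}; the new ingredient is the change of order in \ref{step}. The proof of \ref{peripheral} quotes only two results without proof, namely \ref{controlled} and \ref{shower}.

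\section{Regrading}\label{sec:regrading}

Let $G$ be a graph and $C\subseteq V(G)$. A {\em grading} of $C$ is a map $t$ from $C$ to the integers, and its {\em classes} are the nonempty sets $t^{-1}(i)$. It has {\em width at most $r$} if each class is a subset of $N^r[v]$ for some $v\in V(G)$.

A {\em $t$-descent from $v$} is an induced path $P$ of $G[C]$ with ends $v$ and $u$, such that $t(u)<t(x)$ for every vertex $x\ne u$ of $P$. We call $u$ its {\em foot}. Note that $t$ need not decrease along $P$. A vertex $w\in C$ is {\em clear} of $P$ if $t(w)>t(u)$ and $\{w\}$ is anticomplete to $V(P)\setminus\{v\}$.

Now let $t'$ be a grading of a subset $C'\subseteq C$, and let $S$ be a set of positive integers. We say that $t'$ is an {\em $S$-regrading} of $t$ if for every $v\in C'$ and every $j\in S$ there is a $t$-descent $P$ from $v$ of length $j$, such that every $w\in C'$ with $t'(w)>t'(v)$ is clear of $P$. The definition is designed so that regradings compose.

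\begin{thm}\label{compose}
If $t'$ is an $S$-regrading of $t$, and $t''$ is an $S'$-regrading of $t'$, then $t''$ is an $(S+S')$-regrading of $t$, where $S+S'=\{j+j':j\in S,\ j'\in S'\}$.
\end{thm}
\Proof
Let the domains of $t,t',t''$ be $C\supseteq C'\supseteq C''$, and let $v\in C''$, $j\in S$ and $j'\in S'$. Take a $t'$-descent $P'$ from $v$ of length $j'$ as in the definition of a regrading, with foot $u'$. Then take a $t$-descent $P$ from $u'$ of length $j$ as in that definition, with foot $u$.

Every vertex $x\ne u'$ of $P'$ belongs to $C'$ and satisfies $t'(x)>t'(u')$, and so is clear of $P$. It follows that $P\cup P'$ is an induced path, and indeed a $t$-descent from $v$ of length $j+j'$ with foot $u$. Let $w\in C''$ with $t''(w)>t''(v)$. Then $w$ is clear of $P'$, and in particular $t'(w)>t'(u')$, so $w$ is also clear of $P$. Hence $t(w)>t(u)$, and $\{w\}$ is anticomplete to both $V(P')\setminus\{v\}$ and $V(P)\setminus\{u'\}$. Thus $w$ is clear of $P\cup P'$, which proves \ref{compose}.\done

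The next result is the heart of the paper. Step (1) of its proof is a variant of the square edge lemma of~\cite{longoddholes}; see also~\cite[3.2]{residues}.

\begin{thm}\label{step}
Let $r\ge 0$ and $\tau\ge 1$ be integers, let $G$ be $(r+5,\tau)$-tame, and let $t$ be a grading of $C\subseteq V(G)$ of width at most $r$. Then there is a set $C'\subseteq C$ with $\chi(C')\ge\chi(C)-3\tau^2$, and a grading of $C'$ of width at most $r+5$ that is a $\{2,3\}$-regrading of $t$.
\end{thm}
\Proof
We may assume that $C\ne\emptyset$. For $v\in C$ define
$$e(v)=\min\{t(u):u\in C\cap N^1[v]\},$$
and let $C_1=\{v\in C:e(v)<t(v)\}$. Adjacent vertices of $C\setminus C_1$ have the same value of $t$. So each component of $G[C\setminus C_1]$ lies in one class of $t$, and therefore $\chi(C\setminus C_1)\le\tau$.

Fix a linear order $\prec$ of $C$ such that $u\prec v$ whenever $t(u)<t(v)$. For $v\in C_1$, let $p(v)$ be the first neighbour of $v$ in this order. Thus
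$$t(p(v))=e(v)<t(v)\qquad\text{for all }v\in C_1.$$
Call an edge $vv'$ of $G[C_1]$ {\em square} if neither $p(v)v'$ nor $p(v')v$ is an edge of $G$. (This permits $p(v)=v'$ or $p(v')=v$.) Let $\Gamma$ be the graph with vertex set $C_1$ whose edges are the square edges.

\claim{1}{If $Z\subseteq C_1$ is stable in $\Gamma$, then $\chi(Z)\le\tau$.}
Since $G$ is tame, it is enough to show that $Z$ includes no clique $K$ of $G$ with $|K|=\omega(G)$. Suppose that it does, and choose $y\in K$ with $p(y)$ as late as possible in $\prec$. There is a vertex $z\in K$ such that $p(y)z$ is not an edge: if $p(y)\in K$ we take $z=p(y)$, and otherwise $z$ exists because $K$ is a maximum clique. Now $z\ne y$, since $p(y)$ is adjacent to $y$; and $p(z)\ne p(y)$, since $p(z)$ is adjacent to $z$. Hence $p(z)\prec p(y)$, and so $p(z)y$ is not an edge, by the definition of $p(y)$. But then $yz$ is square, a contradiction. This proves (1).

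\medskip

Say that $y\in C_1$ is {\em good} if there is a path of $\Gamma$ from $y$ to a vertex at $G$-distance at least three from $y$, such that $e(z)\le e(y)$ for all vertices $z$ of the path. Let $C_2$ be the set of good vertices. For each $y\in C_2$, choose a shortest such path $T_y$. Its vertices other than the last are in $N^2[y]$, and so $V(T_y)\subseteq N^3[y]$.

\claim{2}{$\chi(C_1\setminus C_2)\le\tau^2$.}
Let $D$ be the vertex set of a component of $\Gamma[C_1\setminus C_2]$, and choose $y\in D$ with $e(y)$ maximum. Since $y$ is not good, $D\subseteq N^2[y]$, and so $\chi(\Gamma[D])\le\chi(G[D])\le\tau$. Therefore $C_1\setminus C_2$ is a union of $\tau$ sets that are stable in $\Gamma$, and (2) follows from (1).

\medskip

We can now define the new grading. For $v\in C_2$, let
$$t'(v)=\min\{e(y):y\in C_2,\ N^1[v]\cap V(T_y)\ne\emptyset\}.$$
Since $v\in V(T_v)$, this is well defined, and $t'(v)\le e(v)$. If $t'(v)=i$, then $v$ is within distance four of some $y\in C_2$ with $t(p(y))=i$, and hence within distance five of the class $t^{-1}(i)$. So $t'$ has width at most $r+5$. Let
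$$C'=\{v\in C_2:t'(v)<e(v)\}.$$

\claim{3}{$\chi(C')\ge\chi(C)-3\tau^2$.}
If $v,v'\in C_2\setminus C'$ are adjacent, then $t'(v')\le e(v)=t'(v)$, because $v\in N^1[v']\cap V(T_v)$; and by symmetry $t'(v)=t'(v')$. So each component of $G[C_2\setminus C']$ lies in one class of $t'$, and $\chi(C_2\setminus C')\le\tau$. Together with (2) and the bound on $\chi(C\setminus C_1)$, this gives $\chi(C\setminus C')\le\tau^2+2\tau\le 3\tau^2$, and proves (3).

\claim{4}{The restriction of $t'$ to $C'$ is a $\{2,3\}$-regrading of $t$.}
Let $v\in C'$ and $i=t'(v)$; so $i<e(v)$. Choose $y\in C_2$ with $e(y)=i$ and $N^1[v]\cap V(T_y)\ne\emptyset$. Every vertex $z$ of $T_y$ has $e(z)\le i$, so $v$ is not a vertex of $T_y$, and therefore has a neighbour in it. On the other hand, $v$ is not adjacent to both ends of $T_y$, since they are at distance at least three. Consequently there is an edge $zz'$ of $T_y$ such that $v$ is adjacent to $z$ and not to $z'$. We claim that
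$$v\dd z\dd p(z)\qquad\text{and}\qquad v\dd z\dd z'\dd p(z')$$
are the required descents.

We have $t(p(z))=e(z)\le i$ and $t(p(z'))=e(z')\le i$, while every vertex of $C\cap N^1[v]$ has $t$-value at least $e(v)>i$. So $p(z)$ and $p(z')$ are not adjacent to $v$, and have smaller $t$-values than both $v$ and $z$. Also $t(p(z'))<t(z')$, and $p(z')$ is not adjacent to $z$ because $zz'$ is square. Hence both displayed sequences are induced paths, and they are $t$-descents from $v$ of lengths two and three.

Finally, let $w\in C'$ with $t'(w)>i$. Since $e(w)\ge t'(w)>i$, we have $t(w)>i$, and $\{w\}$ is anticomplete to $\{p(z),p(z')\}$. Since $t'(w)>e(y)$, the definition of $t'$ shows that $\{w\}$ is anticomplete to $V(T_y)$, which contains $z$ and $z'$. So $w$ is clear of both descents. This proves (4), and hence \ref{step}.\done

Repeating this step gives the following.

\begin{thm}\label{fan}
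Let $\nu,\tau\ge 1$ and $c\ge 0$ be integers, and let $G$ be $(5\nu+1,\tau)$-tame. Let $t$ be a grading of $C\subseteq V(G)$ of width at most one, where $\chi(C)>c+(3\nu+1)\tau^2$. Then there exist $y\in C$, a set $X\subseteq C\setminus\{y\}$, and $t$-descents $P_1,\dots,P_\nu$ from $y$, such that
\begin{itemize}
\item $G[X]$ is connected, $\chi(X)>c$, and $y$ has a neighbour in $X$; and
\item for $1\le j\le\nu$, the path $P_j$ has length $2\nu+j$, and every vertex of $X$ is clear of $P_j$.
\end{itemize}
\end{thm}
\Proof
Apply \ref{step} $\nu$ times in succession, with $r=1,6,\dots,5\nu-4$. By \ref{compose}, we obtain a set $C'\subseteq C$ with $\chi(C')>c+\tau^2$, and a grading $t'$ of $C'$ of width at most $5\nu+1$ that is a $\{2\nu,2\nu+1,\dots,3\nu\}$-regrading of $t$.

Let $D$ be the vertex set of a component of $G[C']$ with $\chi(D)=\chi(C')$, and let $W$ be the set of vertices of $D$ at which $t'$ takes its least value on $D$. Then $\chi(W)\le\tau$, so some component of $G[D\setminus W]$ has chromatic number more than $c$. Let $X$ be its vertex set. Since $G[D]$ is connected and $W\neq\emptyset$, some $y\in W$ has a neighbour in $X$. Now $t'(w)>t'(y)$ for all $w\in X$, and so the definition of a regrading supplies $P_1,\dots,P_\nu$. This proves \ref{fan}.\done

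\section{Completing the holes}\label{sec:closing}

Here we deduce \ref{tame} from \ref{fan}. We need some terminology from~\cite{consecutive,residues}. A {\em shower} in $G$ consists of pairwise disjoint sets $L_0,\dots,L_k\subseteq V(G)$ and a vertex $s\in L_k$, with these properties:
\begin{itemize}
\item $L_0$ has exactly one member $z_0$, called the {\em head};
\item if $1\le i\le k-1$, then each vertex of $L_i$ has a neighbour in $L_{i-1}$;
\item $L_i$ and $L_j$ are anticomplete whenever $|i-j|\ge 2$; and
\item $G[L_k]$ is connected.
\end{itemize}
Its {\em floor} consists of those vertices of $L_k$ that have a neighbour in $L_{k-1}$. Write $V=L_0\cup\dots\cup L_k$. A {\em recirculator} is an induced path of $G$ between $s$ and $z_0$ whose interior is disjoint from $V$ and anticomplete to $V\setminus\{s,z_0\}$. The following lemma is due to Scott and Seymour~\cite{consecutive}, and we quote it in the form given in~\cite[4.4]{residues}.

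\begin{thm}\label{shower}
If $c\ge 0$ is an integer and $G$ is a graph with $\chi(G)>44c+4\chi^8(G)$, then $G$ contains a shower that has a recirculator and whose floor has chromatic number greater than $c$.
\end{thm}

We will extend the descents of \ref{fan} upwards to the head of a shower, and join $y$ to $s$ by one path that avoids all these extensions. To make the two tasks compatible, we list the vertices of $L_{k-1}$ starting from those that attach furthest from $s$. This device comes from the proof of~\cite[5.1]{residues}. We restate \ref{tame}:

\begin{thm}\label{tame2}
Let $\nu,\tau\ge 1$ and $d\ge 0$ be integers, and let $G$ be $(5\nu+6,\tau)$-tame, with $\chi(G)>1000(d+\nu\tau^2)$. Then $G$ has a $d$-peripheral $\nu$-interval.
\end{thm}
\Proof
Let $c=d+(3\nu+5)\tau^2$. Since $\chi^8(G)\le\tau$ and $88c+4\tau\le 1000(d+\nu\tau^2)$, it follows from \ref{shower} that there is a shower $L_0,\dots,L_k,s$, with head $z_0$ and a recirculator $R$, whose floor has chromatic number more than $2c$. The floor is a subset of $N^k[z_0]$ and $2c>\tau$, so $k\ge 3$. As before, let $V=L_0\cup\dots\cup L_k$.

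For $i\ge 0$, let $M_i$ be the set of vertices of $L_k$ whose distance from $s$ in $G[L_k]$ equals $i$. These sets partition $L_k$, and $M_i,M_j$ are anticomplete when $|i-j|\ge 2$. Hence there exists $r$ such that the set $C$ of floor vertices in $M_r$ satisfies $\chi(C)>c$.

Let $B$ be the set of vertices in $L_{k-1}$ with a neighbour in $C$. For $b\in B$, let $\mu(b)$ be the least $i$ such that $b$ has a neighbour in $M_i$; so $\mu(b)\le r$. List $B$ as $b_1,\dots,b_n$ in such a way that
$$\mu(b_1)\ge\mu(b_2)\ge\dots\ge\mu(b_n).$$
For $v\in C$, let $t(v)$ be the least $i$ such that $v$ is adjacent to $b_i$. Then $t$ is a grading of $C$ of width at most one. Since $c\ge(d+4\tau)+(3\nu+1)\tau^2$, we may apply \ref{fan} to obtain $y,X$ and $P_1,\dots,P_\nu$ as in that theorem, with $\chi(X)>d+4\tau$.

For $1\le j\le\nu$, let $u_j$ be the foot of $P_j$, and let $a_j=b_{t(u_j)}$. Every vertex of $(V(P_j)\cup X)\setminus\{u_j\}$ has $t$-value greater than $t(u_j)$, so $u_j$ is the only neighbour of $a_j$ in $V(P_j)\cup X$. Extend $P_j$ by the edge $u_ja_j$, and then by a path from $a_j$ to $z_0$ with one vertex in each of $L_{k-1},\dots,L_0$. The result is an induced path $Q_j$ between $y$ and $z_0$, of length $2\nu+j+k$.

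Since $\chi(X)>\tau\ge\chi(N^{3\nu+6}[y])$, some $x\in X$ has distance at least $3\nu+7$ from $y$. Let $b=b_{t(x)}$ and $m=\mu(b)$. For each $j$ we have $t(x)>t(u_j)$, and so $m\le\mu(a_j)$. Take a path $w_0\dd\cdots\dd w_m$ with $w_i\in M_i$ for each $i$, such that $w_m$ is adjacent to $b$. Thus $w_0=s$. Define
$$Y=X\cup\{b,w_0,\dots,w_m\}.$$
Then $Y\subseteq V$, the graph $G[Y]$ is connected, and $y$ has a neighbour in $Y$.

\claim{1}{For $1\le j\le\nu$, the set $Y$ is anticomplete to $V(Q_j)\setminus\{y\}$.}
First, $X$ is anticomplete to $V(P_j)\setminus\{y\}$ because its vertices are clear of $P_j$. We saw that it is anticomplete to $\{a_j\}$, and the remaining vertices of $Q_j$ lie in $L_0\cup\dots\cup L_{k-2}$, which is anticomplete to $L_k$.

Next, let $w$ be one of $b,w_m,w_{m-1}$ (omitting the last if $m=0$). Then $w$ is within distance three of $x$, and so has distance at least $3\nu+4$ from $y$. The vertices of $Q_j$ in $L_{k-2}\cup L_{k-1}\cup L_k$ are within distance $3\nu+2$ of $y$, so none of them is equal or adjacent to $w$. The same holds for the other vertices of $Q_j$, since $w\in L_{k-1}\cup L_k$.

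Finally, let $0\le i\le m-2$. Since $i\le r-2$ and $V(P_j)\subseteq M_r$, the set $\{w_i\}$ is anticomplete to $V(P_j)$. Since $i<m\le\mu(a_j)$, it is anticomplete to $\{a_j\}$. It is anticomplete to the rest of $Q_j$ because $w_i\in L_k$. This proves (1).

\medskip

Let $Q$ be a shortest path between $y$ and $s$ in $G[Y\cup\{y\}]$. By (1), each $Q\cup Q_j$ is an induced path of $G[V]$ between $s$ and $z_0$, of length at least three. Consequently $H_j=Q\cup Q_j\cup R$ is a hole, and its length is
$$|E(Q)|+|E(R)|+k+2\nu+j.$$
So $H_1,\dots,H_\nu$ is a $\nu$-interval. It remains to show that it is $d$-peripheral. Let the vertices of $Q$ be $q_0,\dots,q_h$ in order, and let $X_0$ be the set of vertices of $X$ that lie in $N^1[q_i]$ for some $i$.

\claim{2}{$\chi(X_0)\le 4\tau$.}
For $v\in X_0$, let $f(v)$ be the least $i$ with $v\in N^1[q_i]$. If $v,v'\in X_0$ are adjacent, then $q_{f(v)}$ and $q_{f(v')}$ are joined by a walk of length at most three in $G[Y\cup\{y\}]$, and so $|f(v)-f(v')|\le 3$ by the choice of $Q$. Each set $f^{-1}(i)$ is $\tau$-colourable. Using one palette of $\tau$ colours for each residue of $i$ modulo four, we obtain (2).

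\medskip

By (2), $\chi(X\setminus X_0)>d$. The set $X\setminus X_0$ is anticomplete to $V(Q)$ by definition, and to each $V(Q_j)\setminus\{y\}$ by (1). It is a subset of $V\setminus\{s,z_0\}$, and so is also anticomplete to the interior of $R$. Hence it is anticomplete to the vertex sets of all the holes $H_j$. This proves \ref{tame2}, and completes the proof of \ref{peripheral} and \ref{main}.\done

\section{Sparse constricting sets}

It is natural to ask whether the hypothesis of bounded gaps in \ref{gaps} is necessary. It is not, as \ref{powers} shows. All the work for that result is done by two known theorems. The {\em $1$-subdivision} of a graph is obtained by replacing each edge with a path of length two. K\"uhn and Osthus~\cite{kuhnosthus} proved:

\begin{thm}\label{ko}
For all integers $s,k\ge 1$ there exists $D$ such that every graph with average degree at least $D$ either has a subgraph isomorphic to $K_{s,s}$, or has an induced subgraph that is the $1$-subdivision of a graph with average degree at least $k$.
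\end{thm}

Liu and Montgomery~\cite{liumontgomery} proved:

\begin{thm}\label{lm}
There is an integer $k$ such that every graph with average degree at least $k$ has a cycle whose length is a power of two.
\end{thm}

\noindent{\bf Proof of \ref{powers}.}\ \
Let $\kappa\ge 0$, take $k$ from \ref{lm}, and take $D$ from \ref{ko} with $s=\kappa+1$. Let $\omega(G)\le\kappa$ and $\chi(G)>D+1$. If $G$ has a subgraph isomorphic to $K_{s,s}$, then each side of it contains two vertices that are nonadjacent in $G$, and these four vertices induce a hole of length four. So we may assume that there is no such subgraph. Some induced subgraph of $G$ has minimum degree at least $D$; so by \ref{ko}, $G$ has an induced subgraph that is the $1$-subdivision of a graph $J$ with average degree at least $k$. By \ref{lm}, $J$ has a cycle whose length is a power of two. The corresponding cycle of the $1$-subdivision is induced and twice as long. This proves \ref{powers}.\done

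A recent preprint of Liu, Yu and Zeng~\cite[Theorem 1.1]{lyz} makes this argument sharp for multiples of four. They show that an infinite sequence $e_1<e_2<\cdots$ of even integers with $e_1\ge 4$ meets the cycle lengths of all graphs of sufficiently large average degree if and only if $\log e_{i+1}=O(e_i)$, and that the same criterion holds with chromatic number in place of average degree. Granting this, an infinite set $\{f_1<f_2<\cdots\}$ of multiples of four with $f_1=4$ is constricting if and only if $\log f_{i+1}=O(f_i)$. For sufficiency, apply their theorem to $f_2/2,f_3/2,\dots$ in place of \ref{lm}. For necessity, note that a graph with no cycle of length four has clique number at most three.

The proof of \ref{powers} depends on $4$ being a member of the set, and we do not know whether $\{8,16,32,\dots\}$ is constricting. That would follow from a positive answer to the question below, as would the statement, considered in~\cite{consecutive}, that every set of positive lower density is constricting.

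\begin{thm}\label{problem}
{\bf Problem:} Is it true that for all integers $\kappa,D\ge 1$, every graph with clique number at most $\kappa$ and sufficiently large chromatic number has holes of all the lengths $\ell,\ell+1,\dots,D\ell$, for some $\ell\ge 4$?
\end{thm}

We have not been able to answer this. In our proof each additional length costs a fixed amount of chromatic number, and the length of the common path $Q\cup R$ is not controlled, so the number of consecutive lengths obtained need not grow with the lengths of the holes.

\end{document}
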